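# Metastability of the Potts Model with General Interactions and External Field at Fixed Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the $q$-state Potts model on a $d$-dimensional torus of side $L$, with an arbitrary interaction constant for each pair of spins and an asymmetrical external field of order $1/L$. We allow all $q,d\ge2$ and all sufficiently low temperatures, which may stay fixed as $L\to\infty$. We prove that the $q$ pure phases are the only long-lived states and that their lifetimes are asymptotically exponential. Generically, a metastable phase decays through a droplet of the single phase with the lowest nucleation barrier. This is the Stranski–Totomanow form of Ostwald's rule. When no third phase wets this droplet, we compute the exact exponential rate of the lifetime at fixed temperature and show that the critical droplet is a Wulff crystal. The proofs use no monotonicity of the dynamics.

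## 1. Introduction

Near a first-order transition, a system can remain for a long time in a phase other than the equilibrium one. It leaves this phase when a critical droplet of another phase appears. If several phases compete, one must also ask which of them appears. Ostwald observed that it is often not the stable one. Stranski and Totomanow [24] proposed that it is the one with the lowest nucleation barrier. Their rule takes for granted that a droplet made of several phases never beats the best pure droplet.

The Potts model is a standard setting for this question. Ahn [1] treated three spins with equal interactions and distinct fields, on a fixed planar torus as the temperature tends to zero. There the stable phase always wins. Bet, Gallo and Kim [5] treated a three-spin model with unequal interactions and left general $q$ as an open problem.

In this paper we allow any number of spins, any dimension and any ferromagnetic interaction constants, and we do not send the temperature to zero. We obtain the following results:

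- the stability level of every configuration, to surface order;
- the exponential law of the lifetimes and a count of the small eigenvalues of the generator;
- the Stranski–Totomanow rule;
- the exact exponent of the lifetimes, the small eigenvalues and the mixing time at fixed temperature, in the absence of wetting.

The picture is as follows. An interface between spins $i$ and $j$ can lower its cost by inserting thin layers of other spins. Its effective cost is therefore the shortest-path metric $\rho(i,j)$ generated by the interaction constants. A cube of $j$ in a sea of $i$ has a barrier proportional to $\rho(i,j)^d/(h_j-h_i)^{d-1}$. We show that phase $i$ decays through the $j$ minimizing this ratio, which need not be the stable phase. At fixed temperature the cube is replaced by a Wulff crystal.

**Mathematical Obstacles.** The projections used in [1, 5] need not lower the energy for general interactions. We replace them with an isoperimetric inequality in which each spin is weighted by a power of its distance from the background spin. Other traps are excluded by copying the slice of least energy across the torus.

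At fixed temperature the entropy is of volume order, so the energy landscape does not directly control the dynamics. The dynamics is also not attractive. We condition on the spins of a sparse grid of hyperplanes. These spins have negligible entropy, and their free energy has the same landscape as the Hamiltonian. This determines all exponents up to a small relative error. To remove the error, we join two independent samples with nearby macroscopic profiles by flipping their disagreement clusters one after another.

**Relevant Works.** The zero-temperature limit was studied for the Ising model in [21], for the Blume–Capel model in [10, 18], and for Potts models in [1, 5, 6, 20]. At fixed temperature, the exact exponent for the planar Ising model is due to Schonmann and Shlosman [23], and the exponential law in a box of side comparable to the inverse field is proved in [14]. Ostwald's rule was studied numerically for our Hamiltonian in [22].

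We borrow several ideas. The entropy approach to isoperimetric stability is from [11]. Slice copying extends the expansion procedure of [20]. The passage from barriers to eigenvalues follows [15]. Our canonical paths are those of [3, 16], combined with the exchange of disagreement clusters of [4]. The surface-order estimates follow the $L^1$ theory of [7, 9], and the elimination of third phases is in the spirit of [19].

**Outline.** Section 2 defines the model and states the results. Section 3 treats the energy landscape. Section 4 transfers it to the dynamics. Section 5 computes the exact exponents, using a cluster expansion given in the Appendix.

## 2. Model Description and Main Results

Fix $d,q\ge2$ and $S=\{1,\dots,q\}$. For even $L$, let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $\mathcal X=S^\Lambda$ and
$$s=L^{d-1}.$$
Let $J$ be a symmetric matrix with $J(a,a)=0$ and $0<J_{\min}\le J(a,b)\le J_{\max}$ for $a\ne b$. Let $h_1\le\dots\le h_{q-1}<h_q$. Define
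$$P(\sigma)=\sum_{\{x,y\}:\,x\sim y}J(\sigma(x),\sigma(y)),\qquad H(\sigma)=P(\sigma)-\frac1L\sum_xh_{\sigma(x)}.$$

At positive temperature the field must be measured from the coexistence point. By Pirogov–Sinai theory [8, 25], for large $\beta$ there is $z=z(\beta)\in\mathbb R^q$ with the following property. For the Hamiltonian $P-\sum_xz_{\sigma(x)}$ on $\mathbb Z^d$, the constant boundary conditions yield translation-invariant Gibbs measures $\pi^1,\dots,\pi^q$, and
$$\alpha(\beta):=\max_a\max\{|z_a|,\ \pi^a(\sigma(0)\ne a)\}\to0\quad\text{as }\beta\to\infty.$$
For the standard Potts model, $z=0$.

Set $H_\beta=H-\sum_xz_{\sigma(x)}$. The dynamics jumps from $\sigma$ to each $\eta$ differing from it at one site, at rate $c(\sigma,\eta)=e^{-\beta[H_\beta(\eta)-H_\beta(\sigma)]_+}$. It is reversible for $\mu\propto e^{-\beta H_\beta}$.

Write $\mathbf a$ for the configuration with constant spin $a$, and $|\sigma-\eta|$ for the number of sites where $\sigma$ and $\eta$ differ. The *communication height* $\Phi(\sigma,\eta)$ is the minimum, over single-flip paths from $\sigma$ to $\eta$, of the maximum of $H$ along the path. The *stability level* is $\mathcal V_\sigma=\min\{\Phi(\sigma,\eta):H(\eta)<H(\sigma)\}-H(\sigma)$.

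Let $\rho(a,b)$ be the minimum of $\sum_kJ(a_{k-1},a_k)$ over chains $a=a_0,\dots,a_n=b$. For $h_j>h_i$, set
$$\ell_{ij}=\frac{2(d-1)\rho(i,j)}{h_j-h_i},\qquad\Gamma^\star_{ij}=\frac{(d-1)^{d-1}(2\rho(i,j))^d}{(h_j-h_i)^{d-1}},\qquad\Gamma_i^\star=\min_{j:\,h_j>h_i}\Gamma_{ij}^\star.$$
The function $2d\rho(i,j)x^{d-1}-(h_j-h_i)x^d$ on $x\ge0$ has maximum $\Gamma_{ij}^\star$, attained at $\ell_{ij}$.

**Assumption A.** $\Gamma_i^\star\le J_{\min}^d/(3J_{\max})^{d-1}$ for all $i<q$.

This is assumed throughout. It says that the torus is large compared with the critical droplets, and it holds for any $h$ after multiplication by a large constant. The next two assumptions concern one phase $i<q$ and are used only where stated.

**Assumption B.** The minimum defining $\Gamma_i^\star$ is attained at a single spin $j$.

**Assumption C** (no wetting). For this $j$, we have $\rho(i,j)<\rho(i,a)+\rho(a,j)$ for all $a\ne i,j$.

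### 2.1. Results on energy landscape

**Theorem 2.1** (Stability levels). *As $L\to\infty$, we have $\mathcal V_{\mathbf i}=(\Gamma_i^\star+o(1))s$ for $i<q$, and $\mathcal V_\sigma=o(s)$ uniformly over nonconstant $\sigma$.*

### 2.2. Large deviation-type results

Fix a sufficiently small $r>0$, and represent phase $a$ by $\mathcal M_a=\{\sigma:|\sigma-\mathbf a|\le rL^d\}$. Let $T_{\mathcal A}$ be the hitting time of $\mathcal A$. The *lifetime* $T^i$ is the hitting time of $\bigcup_{a\ne i}\mathcal M_a$. Put $\mu_i=\mu(\,\cdot\mid\mathcal M_i)$.

Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of minus the generator. Let $\Gamma^\star_{(1)}\ge\dots\ge\Gamma^\star_{(q-1)}$ be the numbers $\Gamma_i^\star$ in decreasing order.

**Theorem 2.2** (Lifetimes and spectrum). *For every $\delta>0$ there are $c,\beta_0,L_0>0$ such that the following hold for all $\beta\ge\beta_0$ and $L\ge L_0$.*

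*(a) For every $\sigma\in\mathcal X$, we have $\mathbb P_\sigma[T_{\bigcup_a\mathcal M_a}>e^{\delta\beta s}]\le e^{-\beta s}$.*

*(b) For $1\le k<q$, we have $|\log\lambda_k+\beta\Gamma^\star_{(k)}s|\le\delta\beta s$. Moreover, $\lambda_q\ge e^{-\delta\beta s}$.*

*(c) For each $i<q$ there is $\lambda^i$ with $|\log\lambda^i+\beta\Gamma_i^\star s|\le\delta\beta s$ such that every initial law $\vartheta\le e^{c\beta s}\mu_i$ satisfies*
$$\sup_{t\ge0}\big|\mathbb P_\vartheta[T^i>t]-e^{-\lambda^it}\big|\le e^{-c\beta s},\qquad\big|\lambda^i\,\mathbb E_\vartheta[T^i]-1\big|\le e^{-c\beta s}.$$

No relation between $\beta$ and $L$ is required. If $L$ is fixed and $\beta\to\infty$, then $\mu_i(\mathbf i)\to1$, so the process may start from $\mathbf i$.

Under Assumption B, let $\mathcal G_i(\delta)$ be the set of configurations within distance $\delta L^d$ of a $j$-cube of side $\lfloor\ell_{ij}L\rfloor$ in a sea of $i$.

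**Theorem 2.3** (Stranski–Totomanow rule). *Let $i$ satisfy Assumption B. For every $\delta>0$ there are $c,\beta_0,L_0>0$ such that, for $\beta\ge\beta_0$, $L\ge L_0$ and $\vartheta\le e^{c\beta s}\mu_i$, the following hold with $\mathbb P_\vartheta$-probability at least $1-e^{-c\beta s}$.*

*(a) The process visits $\mathcal G_i(\delta)$ between its last visit to $\mathcal M_i$ before $T^i$ and time $T^i$.*

*(b) Until the first visit to $\mathcal G_i(\delta)$, each spin $a\ne j$ with $h_a>h_i$ occupies fewer sites than its own critical volume $(\ell_{ia}L)^d$.*

For example, the Blume–Capel model has spins $-1,0,1$, with $J(a,b)=(a-b)^2$ and $h_a=ah+a^2\lambda$. For $0<\lambda<h$, the phase $-1$ nucleates $0$ if $\lambda<(1-2^{-1/(d-1)})h$, and nucleates $+1$ under the opposite strict inequality. For $d=2$ this recovers the line $h=2\lambda$ found in [10].

### 2.3. Exact exponents at fixed temperature

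Let $\tau_{ij}(\nu)$ be the surface tension at inverse temperature $\beta$. It is the free energy per unit area of an interface with normal $\nu$, and is defined in (5.2). Set
$$W_{ij}=\{x\in\mathbb R^d:x\cdot\nu\le\tau_{ij}(\nu)\text{ for all unit }\nu\},\qquad\hat h_a=\pi^a[h_{\sigma(0)}].$$
The *skeleton* $\bar\sigma$ is obtained from $\sigma$ by erasing all contours of diameter at most $\Delta=\lceil\log^2L\rceil$; see Subsection 4.1.

**Theorem 2.4** (Exact exponents). *There is $\beta_0$ such that the following hold for every fixed $\beta\ge\beta_0$, as $L\to\infty$.*

*(a) If $i$ satisfies Assumptions B and C, then*
$$\frac{\log\mathbb E_{\mu_i}[T^i]}{L^{d-1}}\longrightarrow\Gamma_i(\beta):=|W_{ij}|\,t_c^{d-1},\qquad t_c=\frac{d-1}{\beta(\hat h_j-\hat h_i)}.$$

*(b) Under the same assumptions, let $\delta>0$. With $\mathbb P_{\mu_i}$-probability tending to one, between the last visit to $\mathcal M_i$ before $T^i$ and time $T^i$, the skeleton comes within distance $\delta L^d$ of a translate of the $j$-droplet $Lt_cW_{ij}$ in a sea of $i$.*

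*(c) If every $i<q$ satisfies Assumptions B and C, then for $1\le k<q$ the quantity $-L^{1-d}\log\lambda_k$ tends to the $k$-th largest $\Gamma_i(\beta)$. The mixing time satisfies $L^{1-d}\log t_{\rm mix}\to\max_i\Gamma_i(\beta)$.*

The standard Potts model, which is the model of [1] when $q=3$ and $d=2$, satisfies Assumptions B and C for every $i$, with $j=q$.

**Remark.** We do not compute prefactors. We also do not follow the droplet after it becomes supercritical. The theorems identify the phase that nucleates, and make no claim about which phase first fills the torus.

## 3. Energy Landscape and Proofs

Constants $C,c>0$ depend only on $d,q,J,h,r$ unless stated otherwise. An edge is *broken* if its endpoints have different spins. In this section $o(\cdot)$ refers to $L\to\infty$.

### 3.1. A weighted isoperimetric inequality

For a background spin $a$, define
$$m_a(b)=\rho(a,b)^{\frac d{d-1}},\qquad R_a(\sigma)^d=L^{-d}\sum_xm_a(\sigma(x)),\qquad g_a=\max_{b\ne a}\frac{h_b-h_a}{m_a(b)}.$$
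Put $\varphi_a(t)=2dt^{d-1}-g_at^d$ and $R_*=J_{\min}^{d/(d-1)}/(3J_{\max})$.

**Lemma 3.1.** *If $R=R_a(\sigma)\le R_*$, then $P(\sigma)\ge2dR^{d-1}s$ and $H(\sigma)-H(\mathbf a)\ge\varphi_a(R)s$.*

*Proof.* Assume $R>0$ and write $m(x)=m_a(\sigma(x))$. Let $X$ be a random site with law $m(x)/(RL)^d$. Let $n_k(x)$ be the sum of $m$ over the line through $x$ in direction $k$, and let $\chi_k(x)$ be the indicator that this line contains the spin $a$. Set
$$y_k=\frac{RL\,\rho(a,\sigma(X))}{n_k(X)},\qquad\chi_k=\chi_k(X).$$
Since $\rho(a,\cdot)^d=m_a^{d-1}$, we have, in terms of Shannon entropy,
$$\Theta:=\sum_k\mathbb E\log y_k=\operatorname{Ent}(X)-\sum_k\operatorname{Ent}(X_k\mid X_l,\ l\ne k).$$
Expand $\operatorname{Ent}(X)$ by the chain rule, starting with $X_k$. This shows that $\Theta$ is at least the mutual information between $X_k$ and the other coordinates. In particular $\Theta\ge0$.

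A line containing $a$ is a cycle, so its edges cost at least $2\rho(a,\sigma(x))$ for each of its sites $x$. Average this bound with weights $m(x)/n_k(x)$ and sum over lines:
$$P(\sigma)\ge2R^{d-1}s\sum_k\mathbb E[\chi_ky_k]=2R^{d-1}s\Big(d+\Theta+\sum_k\mathbb E[\chi_ky_k-1-\log y_k]\Big).\tag{3.1}$$
The last integrand is nonnegative if $\chi_k=1$. If $\chi_k=0$, then $n_k\ge LJ_{\min}^{d/(d-1)}$, so $y_k\le1/3$ and the integrand is at least $\log3-1>0$. This proves the first bound. The second follows from $h_b-h_a\le g_am_a(b)$. ∎

For $i<q$, the function $\varphi_i$ is maximal at $t_i=2(d-1)/g_i$, and $\varphi_i(t_i)=2t_i^{d-1}=\Gamma_i^\star$. Assumption A gives $t_i<R_*$. Put $t_q=\max_{i<q}t_i$ and $\Gamma_q^\star=\varphi_q(t_q)\ge2\Gamma^\star_{(1)}$. Each $\varphi_a$ is increasing on $[0,t_a]$.

Define the *valley* $\mathcal W_a=\{R_a\le t_a\}$. For a set $\mathcal W$ of configurations, let $\partial\mathcal W$ consist of its elements having a neighbor outside it. One flip changes $R_a^d$ by $O(L^{-d})$, so
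$$H>H(\mathbf a)\text{ on }\mathcal W_a\setminus\{\mathbf a\},\qquad H\ge H(\mathbf a)+\Gamma_a^\star s-o(s)\text{ on }\partial\mathcal W_a.\tag{3.2}$$
If $R_a(\sigma)\le R_*$, then $|\sigma-\mathbf a|\le3^{-d}L^d$. Thus distinct valleys are disjoint and nonadjacent. We take $r$ so small that $|\sigma-\mathbf a|\le2rL^d$ implies $R_a(\sigma)\le t_a/2$.

**Lemma 3.2.** *Let $i$ satisfy Assumption B. For every $\delta>0$ there is $\kappa>0$ such that, for large $L$, the conditions $|R_i(\sigma)-t_i|\le\kappa$ and $H(\sigma)\le H(\mathbf i)+(\Gamma_i^\star+\kappa)s$ imply $\sigma\in\mathcal G_i(\delta)$.*

*Proof.* Otherwise there are counterexamples with $\kappa\to0$ and $L\to\infty$. Along this sequence every inequality in the proof of Lemma 3.1 is asymptotically an equality. Hence $P/s\to2dt_i^{d-1}$, $\Theta\to0$ and $y_k\to1$ in probability. By Assumption B, spins other than $i,j$ occupy $o(L^d)$ sites.

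Rescale to the unit torus $\mathbb T^d$. By compactness in $BV$, a subsequence converges in $L^1$ to a profile equal to $j$ on a set $E$ and to $i$ elsewhere. The rescaled density of $X$ converges in $L^1$ to the uniform density on $E$. Since $\Theta\to0$, Pinsker's inequality shows that the limit is a product measure. Thus $E=E_1\times\dots\times E_d$ up to a null set. Since $y_k\to1$, we get $|E_k|=t_i\rho(i,j)/m_i(j)=\ell_{ij}$.

Finally, $P$ dominates the total variation of $\rho(i,\sigma(\cdot))$. By lower semicontinuity,
$$\rho(i,j)\ell_{ij}^{d-1}\sum_k\#\partial E_k\le2dt_i^{d-1}=2d\rho(i,j)\ell_{ij}^{d-1}.$$
Each $E_k$ is therefore an arc. So $E$ is a cube of side $\ell_{ij}$, a contradiction. ∎

### 3.2. Proof of stability levels

**Lemma 3.3.** *If $|\sigma-\eta|\le L^{1/8}s$, then $\Phi(\sigma,\eta)\le\max\{H(\sigma),H(\eta)\}+o(s)$, uniformly.*

*Proof.* Let $D=\{\sigma\ne\eta\}$ and $n=\lfloor L^{1/4}\rfloor$. Partition $\Lambda$ into boxes with sides in $[n,2n]$. By averaging over translations, we may assume that at most $C|D|/n=o(s)$ edges within $D$ join different boxes.

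Let $e_B$ be the energy change when $\sigma$ is replaced by $\eta$ in the box $B$ alone. Replacing it in any family of boxes changes the energy by the sum of their $e_B$, up to $C|D|/n$. Make the replacements in increasing order of $e_B$. The partial sums form a convex sequence, so they never exceed $\max\{0,\sum_Be_B\}$. Changing one box site by site costs at most a further $Cn^d=o(s)$. ∎

**Lemma 3.4.** *For every $\sigma$ there is $a\in S$ with $\Phi(\sigma,\mathbf a)\le H(\sigma)+o(s)$, uniformly in $\sigma$.*

*Proof.* Put $k=\lfloor L^{1/40}\rfloor$.

*Step 1. We may assume $P(\sigma)\le C_1ks$.* Partition $\Lambda$ into at most $k^d$ boxes with sides in $[L/k,3L/k]$. If $P(\sigma)>C_1ks$, the edges meeting some box cost more than $C_1(L/k)^{d-1}$. Overwrite this box with spin $1$ in lexicographic order. At each moment the overwritten set has no broken edge inside and has $O((L/k)^{d-1})$ boundary edges. The change of the field term is also $O((L/k)^{d-1})$. Thus the energy rises by only $o(s)$, and it ends strictly lower if $C_1$ is large. Repeat until $P\le C_1ks$.

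*Step 2. Copying slices.* Let $H^\rho\le H$ be the Hamiltonian with $\rho$ in place of $J$. Fix a direction and an interval of slices orthogonal to it. The energy of a slice is the $\rho$-cost of its internal edges plus its field term. Choose a slice of least energy in the interval, and copy it onto the others one at a time, moving outward from it.

No step increases $H^\rho$. Indeed, the energy of the overwritten slice does not increase. On each transversal line, a cost $\rho(a,b)+\rho(b,b')$ is replaced by $\rho(a,b')$.

Apply this to the whole torus in each of the $d$ directions in turn. We obtain $\sigma=\xi_0,\xi_1,\dots,\xi_N=\mathbf a$ with $|\xi_{t+1}-\xi_t|\le s$ and $H^\rho(\xi_t)\le H(\sigma)$.

*Step 3. Return to $H$.* We claim that each $\xi$ with $H^\rho(\xi)\le H(\sigma)$ admits $\xi'$ with $|\xi'-\xi|\le Ck^3s$ and $H(\xi')\le H(\sigma)+o(s)$. Note that every such $\xi$ has at most $Cks$ broken edges.

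Split $\mathbb Z/L\mathbb Z$ into intervals with lengths in $[k^2,2k^2]$. Apply the copying operation in each interval and each direction. A site changes only if its transversal segment contains a broken edge, so at most $Ck^3s$ sites change. The result is constant on boxes, and $H^\rho$ has not increased.

Along each face separating boxes with spins $a\ne b$, insert the intermediate spins of a shortest chain from $a$ to $b$, as layers of thickness one. Resolve conflicts near the rims of the faces arbitrarily. Away from its rim, the face now costs $\rho(a,b)$ per unit area in $H$. The rims add $O(ks/k^2)$ in total. This changes $O(ks)$ sites and changes the field term by $O(ks/L)$. The claim follows.

Now apply Lemma 3.3 to consecutive terms of $\sigma,\xi_0',\dots,\xi_N',\mathbf a$. ∎

*Proof of Theorem 2.1.* Let $h_j>h_i$. For $1\le n\le L-2q$, consider a $j$-cube of side $n$ in a sea of $i$, coated with the layers of a shortest chain. Its energy is
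$$H(\mathbf i)+2d\rho(i,j)n^{d-1}-(h_j-h_i)n^d/L+O(L^{d-2}).$$
These configurations lead from $\mathbf i$ to $\mathbf j$ in steps of $O(s)$ sites. By Lemma 3.3,
$$\Phi(\mathbf i,\mathbf j)\le H(\mathbf i)+\Gamma^\star_{ij}s+o(s).\tag{3.3}$$
Together with (3.2), this determines $\mathcal V_{\mathbf i}$.

For nonconstant $\sigma$, take $a$ from Lemma 3.4. If $H(\sigma)\le H(\mathbf a)$, the path from $\mathbf a$ to $\sigma$ is too low to meet $\partial\mathcal W_a$. Then $\sigma\in\mathcal W_a$, contradicting (3.2). Hence $H(\mathbf a)<H(\sigma)$ and $\mathcal V_\sigma=o(s)$. ∎

## 4. Potential Theory and Proofs

In this section $o(\cdot)$ refers to $\min(\beta,L)\to\infty$. Let $\psi$ be the pressure at coexistence, and let $\mu^0$ be the Gibbs measure on $\Lambda$ with $h=0$. Define
$$w(\sigma)=e^{-\beta H_\beta(\sigma)-\psi L^d},\qquad\mathcal E(f)=\frac12\sum_{\sigma,\eta}w(\sigma)c(\sigma,\eta)(f(\sigma)-f(\eta))^2.$$

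Let $M=\lfloor\min(\beta,L,1/\alpha)^{1/2}\rfloor$ and $\theta=M^{-3/2}$. The *grid* $G$ is the set of sites with some coordinate in $\{\lfloor kL/M\rfloor:0\le k<M\}$. It cuts $\Lambda$ into *blocks* of side at most $L/M$. Since $|G|\le dMs$, there are only $e^{o(\beta s)}$ grid configurations.

### 4.1. Contours and equilibrium estimates

A cube $x+\{0,1\}^d$ is *mixed* if $\sigma$ is not constant on it. A *contour* $\gamma$ is a maximal family of mixed cubes connected through shared vertices, together with their spins. Write $|\gamma|$ for its number of cubes and $P(\gamma)\ge c|\gamma|$ for the cost of its edges. At most $C^k$ contours with $k$ cubes contain a given vertex.

A contour is *small* if its diameter is at most $\Delta$, and *large* otherwise. We use the following standard facts; see [13, Chapter 7]. The cubes adjacent to a small contour $\gamma$ from outside carry one common spin, its *type*. Let $V(\gamma)$ be the set of vertices of $\gamma$ and of the cubes it encloses. *Erasing* $\gamma$ means setting all spins in $V(\gamma)$ equal to the type. This deletes $\gamma$ and the contours it encloses, and leaves the other contours unchanged.

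The skeleton $\bar\sigma$ is obtained by erasing all small contours. We also define $\tilde\sigma$ by erasing only the small contours that avoid $G$. Then $\tilde\sigma=\sigma$ on $G$.

**Proposition 4.1.** *Let $\hat\sigma$ denote either $\bar\sigma$ or $\tilde\sigma$. For every fixed $A>0$,*
$$\sum_\sigma w(\sigma)\exp\big\{\beta(1-\theta)H(\hat\sigma)+\beta A|\sigma-\hat\sigma|/L\big\}\le e^{o(\beta s)}.$$

*Proof.* The partition function of $\mu^0$ is at most $q^{ds}e^{\psi L^d}$. To see this, fix the spins on the $d$ coordinate hyperplanes and repeat them periodically on larger tori. This bounds each constrained partition function by $e^{\psi L^d}$. Replacing $\sigma$ by $\hat\sigma$ changes the field term by at most $C|\sigma-\hat\sigma|/L$. After enlarging $A$, it therefore suffices to bound
$$\mu^0\big[\exp\{\beta(1-\theta)P(\hat\sigma)+\beta A|\sigma-\hat\sigma|/L\}\big].\tag{4.1}$$

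The measure $\mu^0$ is reflection positive through hyperplanes of sites. By the chessboard estimate [13, Chapter 10], the probability that distinct cubes carry prescribed patterns $\zeta$ is at most $\prod_\zeta\mu^0(\zeta^{\rm per})^{1/L^d}$. Here $\zeta^{\rm per}$ is the configuration generated from $\zeta$ by reflections. Let $p(\zeta)$ be $2^{1-d}$ times the cost of the edges of the cube. Comparison with a constant configuration gives, for mixed $\zeta$,
$$\mu^0(\zeta^{\rm per})^{1/L^d}\le e^{-\beta(p(\zeta)-2\alpha)}\le e^{-\beta(1-\theta/2)p(\zeta)}.\tag{4.2}$$
So a given family of contours is present with probability at most $\prod_\gamma e^{-\beta(1-\theta/2)P(\gamma)}$.

Now $P(\hat\sigma)$ is the total cost of the retained contours. Also, $|\sigma-\hat\sigma|$ is at most the sum of $|V(\gamma)|$ over the erased contours. Write each factor $e^{\beta A|V(\gamma)|/L}$ as $1+(e^{\beta A|V(\gamma)|/L}-1)$ and expand. Then (4.1) is at most
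$$\prod_{\gamma\text{ large or meeting }G}\big(1+e^{-\beta\theta P(\gamma)/2}\big)\prod_{\gamma\text{ small}}\big(1+(e^{\beta A|V(\gamma)|/L}-1)e^{-\beta P(\gamma)/2}\big).$$
Since $\beta\theta\to\infty$, the first product is at most $e^{|G|+1}$. For small contours $|V(\gamma)|\le(\min\{|\gamma|,\Delta\}+1)^d$. Hence the logarithm of the second product is at most $\beta As\sum_{k\ge1}C^ke^{-c\beta k}\le s$. ∎

Since $H\ge-Cs$, taking $A$ large gives, for all fixed $b\in\mathbb R$ and $\delta>0$,
$$w\{\sigma:H(\hat\sigma)\ge bs\ \text{ or }\ |\sigma-\hat\sigma|\ge\delta L^d\}\le e^{-\beta bs+o(\beta s)}.\tag{4.3}$$

For $\omega\in S^G$, let $[\omega]$ be the set of configurations equal to $\omega$ on $G$. Choose a minimizer $\eta_\omega$ of $H$ on $[\omega]$, and put $U(\omega)=H(\eta_\omega)$.

**Lemma 4.2.** *Uniformly in $\omega$, we have $w[\omega]=e^{-\beta U(\omega)+o(\beta s)}$.*

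*Proof.* Filling the blocks with one spin shows that $|U(\omega)|$ and $P(\eta_\omega)$ are at most $CMs$. Since $\theta M\to0$, the upper bound follows from Proposition 4.1 for $\tilde\sigma$.

For the lower bound, view $E_a=\{x\notin G:\eta_\omega(x)=a\}$ as a subset of $\mathbb Z^d$. Let $Y$ equal $\omega$ on $G$ and an independent sample of $\pi^a$ on each $E_a$. Let $\mathfrak s_a$ and $e_a$ be the entropy and energy densities of $\pi^a$. The variational principle gives $\psi=\mathfrak s_a-\beta e_a$. The chain rule in lexicographic order gives $\operatorname{Ent}(Y)\ge\sum_a\mathfrak s_a|E_a|$.

An edge inside some $E_a$ has its stationary mean cost. Every other edge has mean cost within $C\alpha$ of its cost in $\eta_\omega$. Hence
$$\mathbb EH_\beta(Y)\le U(\omega)+\sum_ae_a|E_a|+C\alpha Ms.$$
By Jensen's inequality,
$$\log w[\omega]\ge\operatorname{Ent}(Y)-\beta\mathbb EH_\beta(Y)-\psi L^d\ge-\beta U(\omega)-C(1+\beta\alpha)Ms.$$
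The last term is $o(\beta s)$. ∎

Lemma 3.4, applied to $\eta_\omega$, assigns a spin to each $\omega$. Let $\mathcal C_a$ be the union of the sets $[\omega]$ that are assigned the spin $a$. These sets partition $\mathcal X$. Put $w_a=w(\mathcal M_a)$.

**Lemma 4.3.** *We have $w_a=e^{-\beta H(\mathbf a)+o(\beta s)}$, $\ w(\mathcal C_a\triangle\mathcal M_a)\le e^{-c\beta s}w_a$, and*
$$w(\partial\mathcal W_a)\le e^{-\beta\Gamma_a^\star s+o(\beta s)}w_a.\tag{4.4}$$

*Proof.* Fix a small $c_1>0$. Call $\sigma$ *regular* if $H(\tilde\sigma)<H(\mathbf a)+c_1s$ and $|\sigma-\tilde\sigma|<rL^d/2$. By (4.3), the other configurations have total weight at most $e^{-\beta H(\mathbf a)-c_1\beta s/2}$.

Two configurations that agree on $G$ and have $P\le Cs$ differ at $O(L^d/M)$ sites. Indeed, a site of disagreement lies on a segment between grid sites along which one of the two is not constant.

Thus a regular $\sigma$ equal to $a$ on $G$ belongs to $\mathcal M_a$. Lemma 4.2 now gives the lower bound on $w_a$. The upper bound and (4.4) follow from Lemma 3.1 and (4.3), with $\delta$ arbitrarily small.

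Let $\sigma\in[\omega]$ be regular. Then $H(\eta_\omega)<H(\mathbf a)+c_1s$ and $|\eta_\omega-\tilde\sigma|=o(L^d)$. The path from $\eta_\omega$ given by Lemma 3.4 is too low to meet $\partial\mathcal W_a$. Hence $\sigma\in\mathcal C_a$ if and only if $\eta_\omega\in\mathcal W_a$.

If $\sigma\in\mathcal M_a$, then $\eta_\omega\in\mathcal W_a$ by the choice of $r$. Conversely, if $\eta_\omega\in\mathcal W_a$, Lemma 3.1 gives $|\eta_\omega-\mathbf a|\le rL^d/4$ for small $c_1$, so $\sigma\in\mathcal M_a$. Therefore $\mathcal C_a\triangle\mathcal M_a$ contains no regular configuration. ∎

### 4.2. Dirichlet form estimates

A set $D\subset\Lambda$ has *width at most $b$* if it can be ordered so that each initial segment is joined to the rest of $D$ by at most $b$ edges. A *mixture* of $\sigma$ and $\sigma'$ is a configuration that agrees at each site with one of them.

**Lemma 4.4.** *Let $\mathcal P$ be a set of pairs $(\sigma,\sigma')$ whose disagreement sets have width at most $b$. Let $\operatorname{Mix}(\mathcal P)$ be the set of all mixtures of these pairs. Then*
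$$\sum_{(\sigma,\sigma')\in\mathcal P}w(\sigma)w(\sigma')(f(\sigma)-f(\sigma'))^2\le L^{2d}e^{C\beta(b+1)}\,w(\operatorname{Mix}(\mathcal P))\,\mathcal E(f).$$

*Proof.* Fix a suitable ordering for each disagreement set. Exchange the spins of $\sigma$ and $\sigma'$ at its first $t$ sites, obtaining $\xi_t$ and $\xi_t^*$. Only edges between exchanged and unexchanged disagreement sites affect the sum of the two energies. So $w(\sigma)w(\sigma')\le e^{C\beta b}w(\xi_t)w(\xi_t^*)$.

The triple $(\xi_t,\xi_t^*,t)$ determines $(\sigma,\sigma')$. Apply the Cauchy–Schwarz inequality along the path $(\xi_t)$, use that all flip rates are at least $e^{-C\beta}$, and sum over these triples. ∎

Let $f_\omega$ be the $w$-average of $f$ on $[\omega]$. Write $f_a$ for $f_\omega$ when $\omega\equiv a$.

**Proposition 4.5.** *For each $i<q$ there is $i'$ with $h_{i'}>h_i$ such that, for all $f$,*
$$\sum_a\sum_{\sigma\in\mathcal C_a}w(\sigma)(f(\sigma)-f_a)^2\le e^{o(\beta s)}\mathcal E(f),\tag{4.5}$$
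$$w_i(f_i-f_{i'})^2\le e^{\beta\Gamma_i^\star s+o(\beta s)}\mathcal E(f).\tag{4.6}$$

*Proof.* Every subset of $\Lambda\setminus G$ has width at most $C(L/M)^{d-1}=o(s)$: order it block by block, lexicographically within each block. Lemma 4.4 with $\mathcal P=[\omega]^2$ gives
$$\sum_{\sigma\in[\omega]}w(\sigma)(f(\sigma)-f_\omega)^2\le e^{o(\beta s)}\mathcal E(f).\tag{4.7}$$

Suppose $\omega$ and $\omega'$ differ at one site. Flipping that site is a bijection $\sigma\mapsto\sigma'$ from $[\omega]$ to $[\omega']$ that changes weights by a factor at most $e^{C\beta}$. Write
$$f_\omega-f_{\omega'}=(f_\omega-f(\sigma))+(f(\sigma)-f(\sigma'))+(f(\sigma')-f_{\omega'}).$$
Squaring and summing against $w(\sigma)$ gives $w[\omega](f_\omega-f_{\omega'})^2\le e^{o(\beta s)}\mathcal E(f)$.

Now take a path in $\mathcal X$ on which $H\le B$, restrict it to $G$, and erase its loops. The resulting path has length at most $q^{|G|}$, and $U\le B$ along it. By Lemma 4.2, its endpoints satisfy
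$$(f_\omega-f_{\omega'})^2\le e^{\beta B+o(\beta s)}\mathcal E(f).$$
Applied to the path in (3.3), this proves (4.6). Applied to the path from $\eta_\omega$ in Lemma 3.4, it gives $w[\omega](f_\omega-f_a)^2\le e^{o(\beta s)}\mathcal E(f)$ for $[\omega]\subset\mathcal C_a$. Combine this with (4.7) and sum over $\omega$ to obtain (4.5). ∎

### 4.3. Large deviation-type results

*Proof of Theorem 2.2.* By (4.5) and Lemma 4.3,
$$\sum_\sigma w(\sigma)f(\sigma)^2\le e^{o(\beta s)}\mathcal E(f)+4\sum_aw_af_a^2,\tag{4.8}$$
$$w_af_a^2\le e^{o(\beta s)}\mathcal E(f)\quad\text{if }f=0\text{ on }\mathcal M_a.\tag{4.9}$$
We also use that $w_{i'}\ge w_i$ and $\mu_{\min}:=\min_\sigma\mu(\sigma)\ge e^{-C\beta L^d}$.

(a) By (4.8) and (4.9), the process killed on $\bigcup_a\mathcal M_a$ has principal eigenvalue $\lambda\ge e^{-o(\beta s)}$. Its survival probability at time $t$ is at most $\mu_{\min}^{-1/2}e^{-\lambda t}$. This proves (a).

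(b) Impose the $k$ linear conditions that $f_a=0$ for $a=q$ and for the $k-1$ metastable phases with the largest barriers. From any other phase, follow $i\mapsto i'$ until one of these phases is reached. Then (4.6) gives $w_if_i^2\le e^{\beta\Gamma^\star_{(k)}s+o(\beta s)}\mathcal E(f)$. The lower bound on $\lambda_k$ follows from (4.8) and the min-max principle. Imposing $f_a=0$ for all $a$ gives the bound on $\lambda_q$.

For the upper bound, use the indicators of $\mathcal W_q$ and of the valleys of the $k$ metastable phases with the largest barriers. They are orthogonal both in $L^2(w)$ and for $\mathcal E$. Since $\mathcal E(\mathbf 1_{\mathcal W_a})\le qL^dw(\partial\mathcal W_a)$, estimate (4.4) completes the proof.

(c) Let $\lambda^i$ be the principal eigenvalue of the process killed on $\bigcup_{a\ne i}\mathcal M_a$. Estimates (4.6), (4.8) and (4.9) bound it from below, and the test function $\mathbf 1_{\mathcal W_i}$ bounds it from above. Thus $\lambda^i=e^{-\beta\Gamma_i^\star s+o(\beta s)}$. Imposing $f_i=0$ shows that the second eigenvalue $\lambda'$ is at least $e^{-o(\beta s)}$. By spectral decomposition, there is $A_\vartheta$ such that
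$$\big|\mathbb P_\vartheta[T^i>t]-A_\vartheta e^{-\lambda^it}\big|\le\mu_{\min}^{-1/2}e^{-\lambda't}.\tag{4.10}$$

Counting entrances of the stationary process into a set $\mathcal B$ gives
$$\mathbb P_\vartheta[T_{\mathcal B}\le t]\le e^{c\beta s}(1+qL^dt)\,w(\mathcal B)/w_i.\tag{4.11}$$
Take $\mathcal B=\partial\mathcal W_i$, $t_0=e^{\beta\Gamma_i^\star s/2}$ and $c\le\Gamma_i^\star/8$. Both $\mathbb P_\vartheta[T^i\le t_0]$ and $\lambda^it_0$ are then at most $e^{-\beta\Gamma_i^\star s/4}$. By (4.10), $A_\vartheta=1+O(e^{-\beta\Gamma_i^\star s/4})$. This proves the exponential law for $t\le t_0$ and for $t\ge t_0$. Integrating (4.10) over $t\ge t_0$ gives the estimate on the mean. ∎

*Proof of Theorem 2.3.* Let $\mathcal B=\partial\mathcal W_i\setminus\mathcal G_i(\delta)$. By Lemma 3.2 with $\delta/2$ and by (4.3), we have $w(\mathcal B)\le e^{-\beta(\Gamma_i^\star+\kappa)s+o(\beta s)}w_i$. Apply (4.11) at $t=e^{\beta(\Gamma_i^\star+\kappa/2)s}$, together with Theorem 2.2(c). For small $c=c(\delta)$, the process avoids $\mathcal B$ until $T^i$ with probability at least $1-e^{-c\beta s}$.

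On this event, every exit from $\mathcal W_i$ before $T^i$ starts in $\mathcal G_i(\delta)$, which proves (a). In $\mathcal W_i$, a spin $a$ occupies at most $t_i^dL^d/m_i(a)$ sites. This is less than $(\ell_{ia}L)^d$ when $\Gamma^\star_{ia}>\Gamma_i^\star$, which proves (b). ∎

## 5. Surface Tension and Proofs

From now on $\beta$ is large and fixed, and $o(\cdot)$ refers to $L\to\infty$. Constants $C,c$ remain independent of $\beta$. The errors of Section 4 are at most an arbitrarily small constant times $\beta s$ once $\beta_0$ is large.

### 5.1. Surface-order estimates

Summing over the small contours gives a quasilocal Hamiltonian for the skeleton. We view configurations on $\Lambda$ as periodic configurations on $\mathbb Z^d$. The following lemma is proved in the Appendix.

**Lemma 5.1.** *There are translation-covariant energies $\varepsilon_e(\eta)$, defined for the broken edges $e=\{x,y\}$ of configurations $\eta$ on $\mathbb Z^d$, with the following properties.*

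*(a) $|\varepsilon_e(\eta)-\beta J(\eta(x),\eta(y))|\le1$.*

*(b) If $\eta=\eta'$ within distance $k$ of $e$, then $|\varepsilon_e(\eta)-\varepsilon_e(\eta')|\le2e^{-k}$.*

*(c) Put $\mathcal H=\sum_e\varepsilon_e$ and fix $K$. Uniformly over $\eta\in\mathcal X$ without small contours and with $P(\eta)\le Ks$,*
$$\log w\{\bar\sigma=\eta\}=-\mathcal H(\eta)+\frac\beta L\sum_x\hat h_{\eta(x)}+o(s).$$

By (a) and (b),
$$\text{erasing contours of total cost }p\text{ lowers }\mathcal H\text{ by at least }(\beta-C)p.\tag{5.1}$$

Let $a<b$ and let $\nu$ be a unit vector. The *flat* configuration equals $b$ on $\{x\cdot\nu\le0\}$ and $a$ elsewhere. Let $Q_n$ be a cube of side $n$ centered at $0$ with a face normal to $\nu$, oriented measurably in $\nu$. Let $\mathcal I_n$ be the set of configurations that are flat outside $Q_n$ and have no finite contour. Let $\mathcal H_n$ be the sum of $\varepsilon_e$ over the broken edges meeting $Q_n$. Define
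$$Z_n=\sum_{\eta\in\mathcal I_n}e^{-\mathcal H_n(\eta)},\qquad\tau_{ab}(\nu)=\liminf_{n\to\infty}\frac{-\log Z_n}{n^{d-1}}.\tag{5.2}$$
We have
$$(\beta-C)\rho(a,b)|\nu|_1\le\tau_{ab}(\nu)\le(\beta J(a,b)+1)|\nu|_1.\tag{5.3}$$
The upper bound comes from the flat configuration. For the lower bound, $|\nu|_1n^{d-1}+O(n^{d-2})$ lattice lines cross $Q_n$ from $a$ to $b$, and each costs at least $\rho(a,b)$. Moreover, $\mathcal I_n$ has at most $C^{k+n^{d-2}}$ elements with $k$ broken edges meeting $Q_n$, because all their mixed cubes are connected to the flat interface outside $Q_n$.

For $u\in BV(\mathbb T^d;S)$, let $I(u)$ be the sum over $a<b$ of the integral of $\tau_{ab}(\nu)$ on the interface between $a$ and $b$, where $\nu$ points from $b$ to $a$. Put
$$\mathcal F(u)=I(u)-\beta\int\hat h_{u(x)}\,dx.$$
We rescale configurations to $\mathbb T^d$ and write $\|u-u'\|$ for the measure of $\{u\ne u'\}$.

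**Lemma 5.2.** *Let $\delta>0$.*

*(a) For every $u\in BV(\mathbb T^d;S)$ and $K$ there is $\delta'>0$ such that, for large $L$,*
$$w\{P(\bar\sigma)\le Ks,\ \|\bar\sigma-u\|\le\delta'\}\le e^{-(\mathcal F(u)-\delta)s}.$$

*(b) Let $i<j$. If $u$ equals $j$ on a convex polytope inside the open unit cube and $i$ elsewhere, then for large $L$,*
$$w\{\|\bar\sigma-u\|\le\delta\}\ge e^{-(\mathcal F(u)+\delta)s}.$$

*Proof.* By Lemma 5.1(c), it suffices to estimate sums of $e^{-\mathcal H(\eta)}$ over skeletons $\eta$. Below, $C'$ may depend on $\beta$ and $u$.

(a) Fix a small $\kappa>0$. The blow-up theorem for sets of finite perimeter [2, Chapter 3] and Morse's covering theorem give finitely many disjoint closed cubes with the following properties. The $k$-th cube has side $l_k$, is centered at an interface point with tension $\tau_k$, and is oriented as in (5.2). In it, $u$ differs from the flat profile on a set of measure at most $\kappa^2l_k^d$. Finally,
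$$\sum_kl_k^{d-1}\le C',\qquad\sum_k\tau_kl_k^{d-1}\ge I(u)-\kappa.$$
Dilate these cubes to side $n_k=\lfloor l_kL\rfloor$ and move their centers to lattice points.

Let $\eta$ be a skeleton with $P(\eta)\le Ks$ and $\|\eta-u\|\le\delta'$, where $\delta'$ is small. By averaging, there is a concentric cube $Q_k'$, with integer side between $(1-\kappa)n_k$ and $(1-\kappa/2)n_k$, such that:

1. $\eta$ differs from the flat configuration at no more than $C\kappa n_k^{d-1}$ sites within distance $2d$ of $\partial Q_k'$;
2. the sum of $e^{-\operatorname{dist}(e,\partial Q'_k)}$ over the broken edges $e$ of $\eta$ is $O(L^{d-2})$.

Keep $\eta$ in $Q_k'$, extend it by the flat configuration, and erase the finite contours. This gives a translate $\zeta_k$ of an element of $\mathcal I_{n_k}$.

Let $\mathcal R$ consist of the mixed cubes of $\eta$, with their spins, except those that lie in some $Q_k'$ and remain mixed in $\zeta_k$. Properties 1 and 2, Lemma 5.1 and (5.1) give
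$$\mathcal H(\eta)\ge\sum_k\mathcal H_{n_k}(\zeta_k)+c\beta|\mathcal R|-C'\kappa s.$$
The cubes $Q_k'$, the configurations $\zeta_k$ and the set $\mathcal R$ determine the contours of $\eta$.

A component of $\mathcal R$ is either a large contour of $\eta$ or comes within bounded distance of some $\partial Q'_k$. So $\mathcal R$ has $O(s/\Delta+L^{d-2})=o(s/\log L)$ components. Choosing one site in each component gives $\sum_{\mathcal R}e^{-c\beta|\mathcal R|}\le e^{o(s)}$. Therefore
$$\sum_\eta e^{-\mathcal H(\eta)}\le e^{C'\kappa s+o(s)}\prod_kZ_{n_k}\le e^{-(I(u)-C'\kappa)s},$$
with a larger $C'$ in the last bound.

(b) For each facet choose a large $n$ with $Z_n\ge e^{-(\tau_{ij}(\nu)+\kappa)n^{d-1}}$. On the corresponding facet of the dilated polytope, place lattice translates of $Q_n$ along a square array of mesh $n+\sqrt n$, staying at distance $\sqrt L$ from the rim of the facet. Fill each translate with an arbitrary element of $\mathcal I_n$, and use the discretized polytope elsewhere.

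Let $Y$ be the set of sites within a suitable bounded distance of the uncovered part of the boundary of the polytope. Then $|Y|\le\kappa s$ if all the $n$ are large. By Lemma 5.1(a,b), each glued configuration has energy at most $C'\kappa s$ more than the sum of the energies $\mathcal H_n$ of its pieces.

Every contour of a glued configuration meets $Y$. Erase the small ones. By (5.1), the glued configurations leading to a given skeleton $\eta$ have total weight at most $e^{|Y|}e^{-\mathcal H(\eta)}$. These skeletons satisfy $\|\eta-u\|=o(1)$ and $P(\eta)=O(s)$. Their total weight is thus at least $e^{-(I(u)+C'\kappa)s}$. ∎

### 5.2. The saddle

Fix $i,j$ as in Assumptions B and C, and write $W=W_{ij}$. Assumption C gives $\rho(i,j)=J(i,j)$. Let $v_c=|W|t_c^d$ and $t_*=(m_i(j)v_c)^{1/d}$. By (5.3), as $\beta\to\infty$ the set $t_cW$ tends to a cube of side $\ell_{ij}<1/3$. Consequently $t_*\to t_i$ and $\Gamma_i(\beta)/\beta\to\Gamma_i^\star$.

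Let $\mathcal U$ be the set of profiles equal to $j$ on a translate of $t_cW$ and to $i$ elsewhere.

**Lemma 5.3.** *There is $\delta_0>0$, independent of $\beta$, with the following property. If $u\in BV(\mathbb T^d;S)$ is within $\delta_0$ of a $j$-cube of side $\ell_{ij}$ in a sea of $i$, and $R_i(u)=t_*$, then*
$$\mathcal F(u)-\mathcal F(\mathbf i)\ge\Gamma_i(\beta)+c\beta\operatorname{dist}(u,\mathcal U)^2.$$

*Proof.* Write $I(E)$ for the value of $I$ at the profile equal to $j$ on $E$ and to $i$ elsewhere. Let $v_0\le\delta_0$ be the volume where $u\notin\{i,j\}$.

We first remove these other spins. Set $\chi(a)=\rho(i,a)/(\rho(i,a)+\rho(a,j))$. The triangle inequality gives
$$|\chi(a)-\chi(b)|\le\frac{\rho(a,b)}{\rho(i,a)+\rho(a,j)}.$$
By Assumption C and (5.3), every pair $\{a,b\}\ne\{i,j\}$ satisfies $\tau_{ab}(\nu)\ge|\chi(a)-\chi(b)|\tau_{ij}(\pm\nu)+c\beta$. With $E_t=\{\chi(u)>t\}$, the coarea formula and the isoperimetric inequality on $\mathbb T^d$ give
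$$I(u)\ge\int_0^1I(E_t)\,dt+c\beta v_0^{(d-1)/d}.$$

Next we lift $E_t$ to $\mathbb R^d$. For $l\in[1/2,3/4]$, let $B_l$ be the cube of side $l$ concentric with the given one, and let $v(l)=|E_t\setminus B_l|\le\delta_0$. Fix a small $c_2>0$. If $\delta_0^{1/d}<c_2/(4d)$, then $|v'|\le c_2v^{(d-1)/d}$ on a set of positive measure, since otherwise $v^{1/d}$ would become negative. Cut at a generic such $l$, and put $E_t'=E_t\cap B_l$ and $v_t=v(l)$. The cut has area $O(|v'(l)|)$, so
$$I(E_t)\ge I(E_t')+I(E_t\setminus B_l)-C\beta|v'(l)|\ge I(E_t')+c\beta v_t^{(d-1)/d}.$$

Since $\tau_{ij}$ dominates the support function of $W$, the quantitative Wulff inequality [12] gives
$$I(E'_t)\ge d|W|^{1/d}|E_t'|^{(d-1)/d}(1+cA_t^2).$$
Here $A_t$ is the least value of $|E_t'\triangle W'|/|E_t'|$ over homothetic copies $W'$ of $W$ with $|W'|=|E'_t|$.

The condition $R_i(u)=t_*$ gives $|E'_t|=v_c+O(v_0+v_t)$ and $\int(\hat h_u-\hat h_i)=(\hat h_j-\hat h_i)v_c+O(v_0)$. Also,
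$$d|W|^{1/d}v_c^{(d-1)/d}-\beta(\hat h_j-\hat h_i)v_c=\Gamma_i(\beta).$$
For small $\delta_0$, the errors $O(\beta(v_0+v_t))$ are absorbed by the terms of order $(d-1)/d$. We obtain
$$\mathcal F(u)-\mathcal F(\mathbf i)\ge\Gamma_i(\beta)+c\beta\int_0^1(A_t^2+v_0+v_t)\,dt.$$
Since $\operatorname{dist}(u,\mathcal U)\le C(A_t+v_0+v_t)$, the lemma follows. ∎

Define the refined valley $\mathcal W_i'=\{\sigma:R_i(\bar\sigma)\le t_*,\ R_i(\sigma)\le R_*\}$.

**Proposition 5.4.** *We have $w_i=e^{\beta\hat h_is+o(s)}$, $\ \mu_i(\mathcal W_i')\to1$, and*
$$w(\partial\mathcal W_i')\le e^{-\Gamma_i(\beta)s+o(s)}w_i.\tag{5.4}$$
*For every $\delta>0$, the part of $\partial\mathcal W_i'$ where $\operatorname{dist}(\bar\sigma,\mathcal U)\ge\delta$ satisfies (5.4) with a strictly larger constant in place of $\Gamma_i(\beta)$.*

*Proof.* Fix $K$ large and $\delta_1$ small, independently of $\beta$. By (4.3), we may discard all $\sigma$ with $P(\bar\sigma)>Ks$ or $\|\sigma-\bar\sigma\|>\delta_1$. Among the remaining configurations, $\{\bar\sigma=\mathbf i\}\subset\mathcal M_i\subset\mathcal W_i'$. Lemma 5.1(c) gives the lower bound on $w_i$, and $\mu_i(\mathcal W_i')\to1$ follows.

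If $R=R_i(\eta)\le t_*$, then $P(\eta)\ge2dR^{d-1}s$, while
$$\frac1L\sum_x(\hat h_{\eta(x)}-\hat h_i)\le(g_i+C\alpha)R^ds\le\Big(1-\frac1{2d}\Big)P(\eta).$$
So $w\{\bar\sigma=\eta\}\le e^{\beta\hat h_is-c\beta P(\eta)+o(s)}$. Skeletons have only large contours, so the sum of $e^{-c\beta P(\eta)}$ over them is bounded. This gives the upper bound on $w_i$.

One flip changes $\bar\sigma$ at $O(\Delta^d)$ sites. As $t_i<R_*$ and $\delta_1$ is small, the remaining elements of $\partial\mathcal W'_i$ have $R_i(\bar\sigma)=t_*+o(1)$. Take $\kappa$ from Lemma 3.2 for $\delta_0$. By (4.3), we may also discard those with $H(\bar\sigma)>H(\mathbf i)+(\Gamma_i^\star+\kappa)s$. For large $\beta$, everything discarded has weight at most $e^{-(\Gamma_i(\beta)+1)s}w_i$.

By Lemma 3.2, the remaining skeletons accumulate on a compact set of profiles to which Lemma 5.3 applies. Cover this set by finitely many neighborhoods from Lemma 5.2(a). This gives (5.4). Restricting to the profiles with $\operatorname{dist}(u,\mathcal U)\ge\delta$ gives the last assertion. ∎

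### 5.3. Crossing the saddle

Regard a pair $(\sigma,\sigma')$ as one configuration with spins in $S^2$. Call it *good* if its large contours contain at most $s\log L$ cubes.

By (4.2), any $k$ given cubes are all mixed for the pair with $\mu^0\otimes\mu^0$-probability at most $(Ce^{-c\beta})^k$. Summing over families of large contours shows that the number of cubes in them has a bounded exponential moment. Hence the pairs that are not good have $w\otimes w$-weight at most $e^{C\beta s-s\log L}$.

**Lemma 5.5.** *Let $(\sigma,\sigma')$ be good, with $\|\bar\sigma-\bar\sigma'\|\le\delta$ for a small fixed $\delta$. For large $L$, its disagreement set has width at most $C\sqrt\delta\,s$, and every mixture $\xi$ satisfies $\|\bar\xi-\bar\sigma\|\le2\delta$.*

*Proof.* Call $x$ *calm* if $\bar\sigma(x)=\bar\sigma'(x)$ and no large contour of the pair comes within distance $10\Delta$ of $x$. At most $2\delta L^d$ sites are not calm.

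Near a calm site $x$, the pair is constant outside the disjoint islands $V(\gamma)$ of its outermost small contours, and on the outer boundaries of these islands. The nearby contours of $\sigma$ and $\sigma'$ lie inside the islands and are small. So the constant is $(\bar\sigma(x),\bar\sigma'(x))$, whose two entries agree. Hence every mixture $\xi$ also consists of these islands in the same sea, and $\bar\xi(x)=\bar\sigma(x)$. Moreover, a disagreement component containing $x$ lies in one island.

Thus the disagreement components of diameter greater than $\Delta$ contain at most $2\delta L^d$ sites. Partition $\Lambda$ into boxes with sides of order $\sqrt\delta L$. After a suitable translation, at most $C\sqrt\delta\,s$ edges of these components join different boxes. Order their sites box by box, lexicographically within each box. Then append the other components one at a time. This ordering has width at most $C\sqrt\delta\,s+C\Delta^d$. ∎

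**Proposition 5.6.** *For every $\delta>0$ and all large $L$, there is $i'$ with $h_{i'}>h_i$ such that, for all $f$,*
$$w_i(f_i-f_{i'})^2\le e^{(\Gamma_i(\beta)+\delta)s}\mathcal E(f).\tag{5.5}$$

*Proof.* Fix a small $\kappa>0$. Intersect finitely many of the half-spaces defining $W$ to obtain a polytope $\Pi\subset(1+\kappa)W$. Its facet with normal $\nu$ lies at distance $\tau_{ij}(\nu)$ from the origin, so $\int_{\partial\Pi}\tau_{ij}=d|\Pi|$.

For $0\le t\le5t_c/2$, the set $t\Pi$ fits in the unit cube. Let $u_t$ equal $j$ on $t\Pi$ and $i$ elsewhere. Then
$$\mathcal F(u_t)-\mathcal F(\mathbf i)=|\Pi|\big(dt^{d-1}-\beta(\hat h_j-\hat h_i)t^d\big)\le(1+\kappa)^d\Gamma_i(\beta).\tag{5.6}$$
At $t=5t_c/2$ this difference is at most $-c\beta$.

By Lemma 5.2(a), (4.3) and compactness in $t$, for all sufficiently small $\delta'>0$ we have
$$w\{\|\bar\sigma-u_t\|\le7\delta'\}\le e^{-(\mathcal F(u_t)-\kappa)s}\quad\text{for all }t\le5t_c/2$$
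when $L$ is large. Take also $\beta\sqrt{\delta'}\le\kappa$. Choose profiles $u^0=u_0,u^1,\dots,u^N=u_{5t_c/2}$ from this family, with consecutive distances at most $\delta'$. Set $\mathcal A_k=\{\|\bar\sigma-u^k\|\le\delta'\}$. By Lemma 5.2(b), or Lemma 5.1(c) when $k=0$, we have $w(\mathcal A_k)\ge e^{-(\mathcal F(u^k)+\kappa)s}$.

Sample $\sigma_k$ from $\mu(\,\cdot\mid\mathcal A_k)$, independently for $0\le k\le N$. Lemmas 4.4 and 5.5 give
$$\mathbb E\big[(f(\sigma_k)-f(\sigma_{k+1}))^2;\ (\sigma_k,\sigma_{k+1})\text{ good}\big]\le\frac{e^{C\kappa s}e^{-\mathcal F(u^k)s}}{w(\mathcal A_k)w(\mathcal A_{k+1})}\mathcal E(f)\le e^{(\mathcal F(u^{k+1})+C\kappa)s}\mathcal E(f).$$

With probability tending to one, all consecutive pairs are good. By (4.3) and Lemma 4.3, also $\sigma_0\in\mathcal C_i$ with probability tending to one. Since $w(\mathcal A_N)\ge e^{c\beta s}w_i$, Lemma 4.3 shows that $\sigma_N$ avoids every $\mathcal C_a$ with $h_a\le h_i$ with probability tending to one.

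Hence there is $i'$ with $h_{i'}>h_i$ such that, with probability at least $1/(2q)$, all pairs are good, $\sigma_0\in\mathcal C_i$ and $\sigma_N\in\mathcal C_{i'}$. Integrate over this event the inequality
$$\frac{(f_i-f_{i'})^2}{N+2}\le(f_i-f(\sigma_0))^2+\sum_{k<N}(f(\sigma_k)-f(\sigma_{k+1}))^2+(f(\sigma_N)-f_{i'})^2.$$
By (4.5), the first and last terms contribute at most $e^{\Gamma_i(\beta)s/2}\mathcal E(f)/w_i$ for large $\beta$. The other terms are bounded using (5.6) and $w_i=e^{-\mathcal F(\mathbf i)s+o(s)}$. Taking $\kappa$ small proves (5.5). ∎

*Proof of Theorem 2.4.* Repeat the eigenvalue estimates of Subsection 4.3, with $\mathcal W_i'$ in place of $\mathcal W_i$ and with (5.4), (5.5) in place of (4.4), (4.6). The condition $R_i(\sigma)\le R_*$ keeps the valleys disjoint and nonadjacent. The error terms in (4.8) and (4.9) enter additively. For large $\beta$ their exponents are smaller than $\Gamma_i(\beta)s/2$, so they do not affect the result. The valley $\mathcal W_q$ needs no refinement, since $\Gamma_q^\star\ge2\Gamma^\star_{(1)}$.

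We obtain $\lambda^i=e^{-\Gamma_i(\beta)s+o(s)}$, which proves (a) by Theorem 2.2(c). We also obtain the eigenvalue asymptotics in (c). The statement on the mixing time follows from
$$\lambda_1^{-1}\log2\le t_{\rm mix}\le\lambda_1^{-1}\log(4/\mu_{\min}).$$

For (b), let $\mathcal B$ be the part of $\partial\mathcal W_i'$ where $\operatorname{dist}(\bar\sigma,\mathcal U)\ge\delta$. For the initial law $\mu_i$, estimate (4.11) holds without the factor $e^{c\beta s}$. By Proposition 5.4 and (a), with probability tending to one the process avoids $\mathcal B$ until $T^i$. It also avoids $\mathcal M_i\setminus\mathcal W_i'$, whose weight is negligible by (4.3). On this event, its last passage from $\mathcal M_i$ to another phase meets $\partial\mathcal W_i'\setminus\mathcal B$. ∎

## Appendix. The Hamiltonian of the skeleton

*Proof of Lemma 5.1.* Write the field as $\epsilon h$, with $\epsilon=1/L$. Let $\gamma$ be a finite contour of type $a$, and consider configurations on $\mathbb Z^d$ equal to $a$ far away, weighted relative to $\mathbf a$. Let $Z(\gamma)$ be the total weight of those whose only outermost contour is $\gamma$. Let $Z'(\gamma)$ be the total weight of those whose contours are all enclosed by $\gamma$ and disjoint from it. Put $\mathsf K_\epsilon(\gamma)=Z(\gamma)/Z'(\gamma)$.

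Substituting $Z=\mathsf K_\epsilon Z'$ recursively gives
$$w\{\bar\sigma=\eta\}=w(\eta)\prod_a\Xi_a.$$
Here $\Xi_a$ is the partition function of vertex-disjoint small contours of type $a$ with activities $\mathsf K_\epsilon$. A contour is allowed if $\eta=a$ on every cube meeting it. This local condition suffices because a small contour cannot enclose a large one.

At the coexistence point all contours are stable, that is, $\mathsf K_0(\gamma)\le e^{-c\beta|\gamma|}$ [8, 25]. For small $\gamma$ and complex $|\epsilon|\le c/(\beta\Delta^d)$, every term of $Z$ and $Z'$ changes by a factor close to one. So $|\mathsf K_\epsilon|\le2\mathsf K_0$. The cluster expansion [17] gives
$$\log\Xi_a=\sum_{A:\ \eta=a\text{ on }A}\phi^a_\epsilon(A),\qquad\sum_{A\ni0}e^{\operatorname{diam}A}\sup_\epsilon|\phi_\epsilon^a(A)|\le\frac1q,$$
where the sets $A$ are connected and the coefficients are translation invariant and analytic in $\epsilon$. Sets of diameter greater than $\Delta$ contribute $o(1)$ in total. The other coefficients coincide with those of the expansion on $\mathbb Z^d$ without any restriction on the contours. At $\epsilon=0$ the latter expansion obeys the same bound.

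Let
$$\psi_a(\epsilon)=\beta(z_a+\epsilon h_a)+\sum_{A\ni0,\ \operatorname{diam}A\le\Delta}\frac{\phi_\epsilon^a(A)}{|A|}.$$
At $\epsilon=0$, the unrestricted series is the expansion of the pressure $\psi$. Its termwise derivative is the expansion of $\beta\pi^a[h_{\sigma(0)}]$. Cauchy's estimate for the second derivative therefore gives $\psi_a(1/L)=\psi+\beta\hat h_a/L+o(1/L)$.

Extract this volume term. What remains involves only sets containing a broken edge. In these terms we may replace $\phi^a_\epsilon$ by $\phi_0^a$, at a cost $o(P(\eta))$. Thus
$$\log w\{\bar\sigma=\eta\}=-\beta P(\eta)-\sum_A\phi(A,\eta)+\frac\beta L\sum_x\hat h_{\eta(x)}+o(s),$$
where
$$\phi(A,\eta)=\sum_a\phi_0^a(A)\Big(\frac{|A\cap\{\eta=a\}|}{|A|}-\mathbf 1_{\{\eta=a\text{ on }A\}}\Big).$$
Share each $\phi(A,\eta)$ equally among the broken edges in $A$. Let $\varepsilon_e(\eta)$ be $\beta$ times the cost of $e$, plus the shares that $e$ receives. Properties (a), (b) and (c) follow. ∎
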